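\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\sign{\operatorname{sign}}
\def\rhot{\rho^{(2)}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\begin{document}

\title{Complexity of surgery manifolds and third differences of rho invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $n$-surgery on any knot has complexity $|n|$ up to an explicit additive constant, using a sharp bound for third differences of rho invariants. As an application, the lens space $L(n,1)$ has complexity $n-3$ for every $n\ge4$, as conjectured by Matveev and by Jaco and Rubinstein.
\end{abstract}

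\maketitle

\section{Main results}

In \cite{Cha1}, Cha used Cheeger--Gromov invariants to prove that the complexity of $n$-surgery on a knot grows linearly in $|n|$. In this paper we determine that complexity up to an additive constant. The new ingredient is an estimate for an alternating sum of eight rho invariants.

\subsection*{Complexity of integral surgeries}

The \emph{complexity} $c(M)$ of a closed 3-manifold $M$ is the least number of tetrahedra from which $M$ can be assembled by affine face pairings. For a knot $K\subset S^3$, write $M(K,r)$ for the result of surgery with slope $r$, $c(K)$ for the crossing number, and $g(K)$ for the Seifert genus.

\begin{theoremalpha}\label{A}
For every knot $K$ and every integer $n\ne0$,
\[
|n|-3-4g(K)\le c(M(K,n))\le |n|+8c(K).
\]
In particular, $c(M(K,n))/|n|\to1$ as $|n|\to\infty$.
\end{theoremalpha}

Since $2g(K)\le c(K)$, this improves both sides of the estimate
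\[
\frac{|n|-3-6c(K)}{627419520}\le c(M(K,n))\le 96|n|+128c(K)
\]
of \cite[Theorem A]{Cha1}. For \emph{even} $n$, Jaco, Rubinstein, Spreer and Tillmann \cite{JRST} determined $c(M(K,n))$ up to an additive constant, for which their general bound is exponential in $c(K)$. Their method needs a nonzero class in $H^1(M;\Z_2)$, so it does not apply to odd $n$. The main content of Theorem~\ref{A} is the lower bound. The upper bound combines standard constructions from \cite{Mat,JR}.

The layered triangulation of $L(n,1)$ has $n-3$ tetrahedra for $n\ge4$ \cite{JR}. Taking $K$ to be the unknot therefore gives an exact value.

\begin{corollaryalpha}\label{B}
For every $n\ge4$, $c(L(n,1))=n-3$.
\end{corollaryalpha}

This is the case $q=1$ of the conjecture of Matveev \cite{Mat} and Jaco--Rubinstein \cite{JR} on $c(L(p,q))$. It was proved for even $n$ by Jaco, Rubinstein and Tillmann \cite{JRT}, and recently for multiples of $3$ by Hobkirk and Spreer \cite{HS}. For $n$ prime to $6$, the best explicit linear bound we know of is Lim's $c(L(n,1))\ge(n-3)/4043520$ \cite{Lim}.

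The lower bound in Theorem~\ref{A} comes from a finer one involving signatures. For a Seifert matrix $A$ of $K$ and $\omega\in S^1$, let
\[
\sigma_K(\omega)=\sign\big((1-\omega)A+(1-\bar\omega)A^T\big),
\]
with the convention that the right-handed trefoil has $\sigma_K(-1)=-2$. Let $\bar\sigma(K,n)$ be the mean of $\sigma_K$ over all $n$th roots of unity.

\begin{theoremalpha}\label{C}
Let $n\ge2$ and $\omega=e^{2\pi i\lfloor n/2\rfloor/n}$. Then
\[
c(M(K,n))+1\ge
\begin{cases}
|n-2+2\sigma_K(-1)| & \text{for $n$ even},\\
|n-\frac52+2\sigma_K(\omega)-\frac12\sigma_K(\omega^2)| & \text{for $n$ odd}.
\end{cases}
\]
Also, $c(M(K,n))+1\ge\frac12\big(3|\bar\sigma(K,n)|-n+1\big)$.
\end{theoremalpha}

At an additive cost of $1$, the last inequality replaces the denominator $627419520$ by $2$ in \cite[Theorem B]{Cha1}. The same then holds for the gap between complexity and Gromov norm derived from it in \cite[Theorem C]{Cha1}.

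\subsection*{Rational surgeries}

For coprime $p>q\ge1$, let $p/q=[a_1,\dots,a_m]$ be the regular continued fraction with $a_m\ge2$, and put $S(p,q)=a_1+\dots+a_m$.

\begin{theoremalpha}\label{D}
For every knot $K$,
\[
S(p,q)-25m-4g(K)-1\le c(M(K,\pm p/q))\le S(p,q)+8c(K).
\]
Moreover, $c(M(K,\pm p/q))+1\ge\frac1{59}\big(S(p,q)-4g(K)\big)$.
\end{theoremalpha}

The full lens space conjecture asserts that $c(L(p,q))=S(p,q)-3$ for $p\ge4$. We do not prove it, but Theorem~\ref{D} confirms it up to an error $O(\log 2q)$. Lackenby and Purcell \cite{LP} showed that $c(L(p,q))$ and $S(p,q)$ agree up to a universal multiplicative constant. The last assertion gives an explicit constant and extends their result to surgeries on all knots.

\subsection*{Rho invariants and complexity}

A \emph{character} of $M$ is a class $\xi\in H^1(M;\Q/\Z)$. Let $\rho(\xi)=\rho(M,\xi)$ be its Atiyah--Patodi--Singer, or Casson--Gordon, invariant. For a function $F$ of characters, put $\Delta_\alpha F(\xi)=F(\xi+\alpha)-F(\xi)$. All the lower bounds above rest on the following inequality.

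\begin{theoremalpha}\label{E}
Let $M$ be an oriented rational homology 3-sphere. For all characters $\xi,\alpha_1,\alpha_2,\alpha_3$,
\[
|\Delta_{\alpha_3}\Delta_{\alpha_2}\Delta_{\alpha_1}\rho(\xi)|\le2c(M)+2.
\]
In particular, $|4\rho(\xi)-\rho(2\xi)|\le2c(M)+2$.
\end{theoremalpha}

Equality is attained on $L(n,1)$ for every even $n\ge4$. The proof also applies to the Cheeger--Gromov invariant $\rhot$.

\begin{theoremalpha}\label{F}
For every closed connected oriented 3-manifold $M$ and every homomorphism $\phi\colon\pi_1(M)\to G$,
\[
|\rhot(M,\phi)|\le6(c(M)+1).
\]
If $M$ is a rational homology sphere and $G$ is abelian, then $6$ can be replaced by $\frac23$.
\end{theoremalpha}

For comparison, Cha's universal bound is $209139840\,c(M)$ \cite{Cha2}, and Lim's is $189540$ times the number of tetrahedra in a simplicial triangulation \cite{Lim}.

\section{Proofs of the complexity bounds}

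Section~\ref{s:double} contains a cut-and-paste estimate, which is applied three times in Section~\ref{s:third} to prove Theorem~\ref{E}. Theorem~\ref{F} is proved in Section~\ref{s:CG}, and Theorems~\ref{A} and~\ref{C} in Sections~\ref{s:lower} and~\ref{s:upper}.

\subsection{Rho invariants and doubling}\label{s:double}

Manifolds are compact and oriented, and may be disconnected. A character $\xi$ defines a unitary local system $\C_\xi$ with holonomy $e^{2\pi i\xi}$. We write $b_1(X;\xi)=\dim H_1(X;\C_\xi)$.

We use the following standard properties of $\rho$ for closed 3-manifolds \cite{APS,CG}. It is additive under disjoint union and changes sign with the orientation. It satisfies $\rho(Y,0)=0$ and $\rho(Y,-\xi)=\rho(Y,\xi)$. For a character $\xi$ of a 4-manifold $W$,
\begin{equation}\label{defect}
\rho(\partial W,\xi)=\sign_\xi W-\sign W,
\end{equation}
where $\sign_\xi W$ is the signature of the intersection form on $H_2(W;\C_\xi)$.

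For a closed surface $\Sigma$ and any character $\xi$ of $\Sigma\times S^1$, we have
\begin{equation}\label{product}
\rho(\Sigma\times S^1,\xi)=0.
\end{equation}
Indeed, the product of a hyperelliptic involution with a reflection of $S^1$ reverses orientation and takes $\xi$ to $-\xi$.

Suppose a closed 3-manifold is split along a closed surface as $Y=P\cup_\Sigma Q$. Let $DP=P\cup_\Sigma-P$ be the double, and let $r\colon DP\to P\subset Y$ be the folding map. If a character $\alpha$ of $Y$ vanishes on $Q$, it has a lift to
\[
H^1(Y,Q;\Q/\Z)=H^1(P,\Sigma;\Q/\Z).
\]
Fix a lift, and extend it by zero over $-P$ to obtain a character $\alpha'$ of $DP$.

\begin{lemma}\label{double}
For every character $\xi$ of $Y$,
\[
\big|\rho(Y,\xi+\alpha)-\rho(Y,\xi)-\rho(DP,r^*\xi+\alpha')\big|\le\tfrac12b_1(\Sigma;\xi).
\]
\end{lemma}

This is a form of Wall's non-additivity theorem \cite{Wall}. We give a direct proof.

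\begin{proof}
Let $W$ be $Y\times[-2,2]$ with the interior of $P\times[-1,1]$ removed, so that $\partial W=Y\sqcup-Y\sqcup-DP$. Reflection in the interval reverses orientation, so $\sign W=0$.

The upper and lower halves of $W$ meet in $Q\times0$. Pull the lift of $\alpha$ back to the upper half, extend it by zero over the lower half, and add the pullback of $\xi$. The resulting character $\eta$ restricts to $\xi+\alpha$, $\xi$ and $r^*\xi+\alpha'$ on the three parts of $\partial W$. By \eqref{defect}, it suffices to bound the rank of the intersection form with coefficients in $\C_\eta$.

Now $W$ deformation retracts to $DP\cup_\Sigma(Q\times0)$. With these coefficients there is an exact sequence
\[
H_2(DP)\oplus H_2(Q)\to H_2(W)\to H_1(\Sigma)\to H_1(DP)\oplus H_1(Q).
\]
Since $Q\times0$ slides to $Q\times2$, the image of the first map comes from $\partial W$, and so lies in the radical of the form. The rank is therefore at most the dimension of $\ker(H_1(\Sigma)\to H_1(Q))$. By Poincar\'e--Lefschetz duality this dimension is $\frac12b_1(\Sigma;\xi)$.
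\end{proof}

\subsection{Third differences and triangulations}\label{s:third}

Passages of 2-handles over 1-handles are always counted geometrically, without signs.

\begin{lemma}\label{handles}
A closed connected 3-manifold $M$ has a handle decomposition with one 0-handle, one 3-handle, and $h\le c(M)+1$ handles of each of the indices $1$ and $2$, in which each 2-handle passes over 1-handles at most three times in total. If $b_1(M)=0$, we may also require that each 1-handle is passed over at least twice in total.
\end{lemma}

\begin{proof}
A triangulation with $t=c(M)$ tetrahedra and $v$ vertices has $2t$ triangles and $t+v$ edges. Thicken it to a handle decomposition. Merge the 0-handles along a maximal tree of the 1-skeleton, and the 3-handles along a maximal tree of the dual graph. This gives the first assertion, with $h=t+1$.

If a 1-handle is passed over exactly once, cancel it against the 2-handle concerned. The other attaching circles miss this 1-handle, so they are unchanged. Repeat as long as possible. A 1-handle which is never passed over would force $b_1(M)>0$.
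\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
We may assume $\alpha_1\ne0$. Take a handle decomposition with both properties in Lemma~\ref{handles}. Call a 1-handle \emph{active} if $\alpha_1$ is nonzero on the loop it determines. (For characters of order two, this is the distinction between odd and even edges in \cite{JRT}.)

Let $u$ be the number of inactive 1-handles, and let $f_j$ be the number of 2-handles passing exactly $j$ times over active 1-handles. Since $\alpha_1$ vanishes on each attaching circle, $f_1=0$. Counting 2-handles, and then passages over inactive 1-handles, gives
\begin{equation}\label{count}
h=f_0+f_2+f_3,\qquad 2u\le3f_0+f_2.
\end{equation}

\emph{First difference.}
Let $Q$ be the union of the 0-handle, the inactive 1-handles, and the $f_0$ 2-handles which avoid the active 1-handles. Let $P$ be the union of all the other handles. Both are connected, since every handle of $P$ meets the 3-handle. As $b_1(M)=0$, the Mayer--Vietoris sequence shows that $\Sigma=P\cap Q$ is connected. Its genus is $1-\chi(Q)=u-f_0$.

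The character $\alpha_1$ vanishes on $Q$. Put $D=DP$, let $r\colon D\to M$ be the folding map, and define
\[
F(\xi)=\rho(D,r^*\xi+\alpha_1').
\]
Since $\frac12b_1(\Sigma;\xi)$ is at most the genus, Lemma~\ref{double} gives
\begin{equation}\label{one}
|\Delta_{\alpha_1}\rho(\xi)-F(\xi)|\le u-f_0\quad\text{for all }\xi.
\end{equation}

\emph{Second difference.}
An active 1-handle $e$ meets $\Sigma$ exactly in its two attaching discs. Its double is thus a solid torus $T_e\subset D$. Let $T$ be the union of these disjoint solid tori. Since $r(T_e)$ is a ball, every character pulled back from $M$ vanishes on $T$. On the other hand, $\alpha_1'$ takes the value $\pm\alpha_1(e)\ne0$ on each longitude of $T_e$. Hence $r^*\xi+\alpha_1'$ is nonzero on every torus $\partial T_e$, and the twisted homology of $\partial T$ vanishes.

Let $Z$ be the double of $D\smallsetminus\operatorname{int}T$, with folding map $r_1\colon Z\to D$, and put $\pi=r\circ r_1$. Apply Lemma~\ref{double} to $D$ and the character $r^*\alpha_2$, which vanishes on $T$. The error term is zero, so
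\begin{equation}\label{two}
\Delta_{\alpha_2}F(\xi)=\rho(Z,\pi^*\xi+\gamma),\qquad
\gamma=r_1^*\alpha_1'+(r^*\alpha_2)'.
\end{equation}
Here $\gamma$ is independent of $\xi$. Since $(r^*\alpha_2)'$ vanishes on $\partial T\subset Z$, the character $\pi^*\xi+\gamma$ is nonzero on every longitude in $\partial T_e$.

\emph{Third difference.}
Let $V$ be the union of the 3-handle and the 2-handles of $P$. Its boundary is divided into $V\cap\Sigma$ and the side annuli of the active 1-handles. The manifold $Z$ consists of four copies of $V$: we doubled first along $V\cap\Sigma$, and then along the copies of the annuli.

Consider a 2-handle $f$ of $V$ passing $j\in\{2,3\}$ times over active 1-handles. Its core is a $2j$-gon, whose sides lie alternately in $V\cap\Sigma$ and in the annuli. The four copies of this polygon form a closed connected surface $\Sigma_f\subset Z$ with $4$ faces, $4j$ edges and $2j$ vertices. Thus $\chi(\Sigma_f)=4-2j$. Moreover $\pi^{-1}(f)=\Sigma_f\times I$, so $\Sigma_f$ is orientable.

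A side running over $e$ doubles to a longitude in $\partial T_e$. Therefore $\pi^*\xi+\gamma$ is nonzero on $\Sigma_f$. The twisted $H_0$ and $H_2$ of $\Sigma_f$ then vanish, and
\[
b_1(\Sigma_f;\pi^*\xi+\gamma)=2j-4.
\]
The closure of the complement of $\bigsqcup_f\Sigma_f\times I$ in $Z$ is mapped by $\pi$ into the 3-handle, so $\pi^*\alpha_3$ vanishes on it. Apply Lemma~\ref{double} to this splitting of $Z$. The double is $\bigsqcup_f\Sigma_f\times S^1$, which contributes nothing by \eqref{product}. The splitting surface consists of two copies of each $\Sigma_f$. Using \eqref{two}, we obtain
\begin{equation}\label{three}
|\Delta_{\alpha_3}\Delta_{\alpha_2}F(\xi)|\le2f_3.
\end{equation}

Combining \eqref{three} with four instances of \eqref{one}, and then using \eqref{count}, we find
\[
|\Delta_{\alpha_3}\Delta_{\alpha_2}\Delta_{\alpha_1}\rho(\xi)|
\le4(u-f_0)+2f_3\le2(f_0+f_2+f_3)=2h\le2c(M)+2.
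\]
The last assertion follows because
\[
\Delta_\xi^3\rho(-\xi)=\rho(2\xi)-3\rho(\xi)+3\rho(0)-\rho(-\xi)=\rho(2\xi)-4\rho(\xi).\qedhere
\]
\end{proof}

\subsection{Cheeger--Gromov invariants}\label{s:CG}

The invariant $\rhot(M,\phi)$ satisfies \eqref{defect} with the $L^2$-signature in place of $\sign_\xi$, and depends only on $M$ and $\ker\phi$; see \cite[Section 2]{Cha2}. When $\phi$ has finite abelian image, decomposing the regular representation shows that it is the mean of $\rho(M,\xi\circ\phi)$ over the characters $\xi$ of the image.

\begin{proof}[Proof of Theorem~\ref{F}]
Suppose first that $M$ is a rational homology sphere, and let $R=\max_\xi|\rho(M,\xi)|$. Theorem~\ref{E} gives $4R\le2c(M)+2+R$, that is,
\begin{equation}\label{max}
R\le\tfrac23(c(M)+1).
\end{equation}
Averaging proves the second assertion.

For the first, note that Lemma~\ref{double} has an $L^2$ version. Replace $\xi$ by a map $Y\to BG_1$, the lift of $\alpha$ by a map $(Y,Q)\to(BG_2,*)$, and their sum by the pair of maps to $B(G_1\times G_2)$. The same proof, with von Neumann dimensions, bounds the error by half the first $L^2$-Betti number of $\Sigma$. This is at most the sum of the genera of the components of $\Sigma$.

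Work over $G\times G\times G$, and let $\alpha_i$ be $\phi$ in the $i$th factor. Of the eight homomorphisms in the third difference at the trivial homomorphism, one is trivial and seven have kernel $\ker\phi$. The third difference is thus $(1-3+3)\rhot(M,\phi)=\rhot(M,\phi)$.

Take the decomposition in the first assertion of Lemma~\ref{handles}. Repeat the three doublings with $Q$ equal to the 0-handle and with all 1-handles treated as active. The first has no error, since $\partial Q$ is a sphere. The second is along $h$ tori and is used twice, so its total error is at most $2h$. In the third, each $\Sigma_f$ has total genus at most two, so the error is at most $4h$. Finally, the homomorphism on each component of $\Sigma_f\times S^1$ is the product of a homomorphism from the surface group to $G\times G$ and one from $\pi_1(S^1)$ to $G$. Reflection of $S^1$ preserves its kernel, so its $\rhot$-invariant is zero. Hence $|\rhot(M,\phi)|\le6h$.
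\end{proof}

\subsection{Lower bounds for integral surgeries}\label{s:lower}

Put $\beta(x)=2\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part. We recall Gilmer's formula \cite[Theorem 3.6]{Gil}, which was also used in \cite{Cha1}. Let $M$ be integral surgery on a link with linking matrix $\Lambda$. Let an epimorphism $\phi\colon H_1(M)\to\Z_d$ send the $i$th meridian to the class of an integer $v_i>0$. Form a link $L'$ by replacing the $i$th component with $v_i$ parallels along its framing. Then, for $0<k<d$,
\[
\rho(M,k\phi/d)=\sigma_{L'}(e^{2\pi ik/d})-\sign\Lambda+\beta(k/d)\,v^T\Lambda v.
\]

Let $\xi_k$ be the character of $M(K,p/q)$ with value $k/p$ on the meridian. For an integer slope $n>0$, the formula reads
\begin{equation}\label{integral}
\rho(M(K,n),\xi_k)=\sigma_K(e^{2\pi ik/n})-1+\frac{2k(n-k)}n\qquad(0<k<n).
\end{equation}
In general, $M(K,p/q)$ is integral surgery on $K$ together with a chain of unknots which starts with a meridian of $K$. Take $v_1=1$ on $K$. Then $L'$ is the connected sum of $K$ with the corresponding link for the unknot $U$. By additivity of signatures,
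\begin{equation}\label{rational}
\rho(M(K,p/q),\xi_k)=\rho(M(U,p/q),\xi_k)+\sigma_K(e^{2\pi ik/p}).
\end{equation}

We also need the estimate
\begin{equation}\label{genus}
|\sigma_K(\omega)-\sigma_K(\omega')|\le2g(K)\qquad(\omega,\omega'\in S^1).
\end{equation}
To see this, take $A$ of size $2g(K)$. The estimate is clear if $\omega$ or $\omega'$ is $1$. Otherwise, after positive rescaling, both Hermitian matrices have the form $(A+A^T)+\lambda i(A-A^T)$ with $\lambda\in\R$. Their difference has symmetric spectrum, hence at most $g(K)$ eigenvalues of each sign. Adding a positive semidefinite form of rank one raises the signature by $0$, $1$ or $2$, and \eqref{genus} follows.

\begin{proof}[Proof of Theorem~\ref{C}]
Let $k=\lfloor n/2\rfloor$. If $n$ is even then $2\xi_k=0$, and if $n$ is odd then $2\xi_k=\xi_{n-1}$. By \eqref{integral},
\[
4\rho(\xi_k)-\rho(2\xi_k)=
\begin{cases}
2n-4+4\sigma_K(-1)&\text{for $n$ even},\\
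2n-5+4\sigma_K(\omega)-\sigma_K(\omega^2)&\text{for $n$ odd}.
\end{cases}
\]
Theorem~\ref{E} now gives the first assertion. The mean of $\rho$ over all $n$ characters is $\bar\sigma(K,n)+(n-1)(n-2)/(3n)$. Its absolute value is at least $|\bar\sigma(K,n)|-(n-1)/3$, so \eqref{max} gives the second assertion.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{A}]
Passing to the mirror image reverses the sign of the slope, and the case $n=1$ is vacuous. So let $n\ge2$. For even $n$, use Theorem~\ref{C} and $|\sigma_K(-1)|\le2g(K)$. For odd $n$, Theorem~\ref{C} and \eqref{genus} give
\[
c(M(K,n))\ge n-\tfrac72+\tfrac32\sigma_K(\omega)+\tfrac12\big(\sigma_K(\omega)-\sigma_K(\omega^2)\big)\ge n-\tfrac72-4g(K).
\]
The complexity is an integer, so it is at least $n-3-4g(K)$.
\end{proof}

\subsection{Upper bounds}\label{s:upper}

Set $S(1,1)=1$. We show that $c(M(K,p/q))\le S+8c(K)$ for $p/q\ge1$, where $S=S(p,q)$. Together with mirror images, this gives the upper bounds in Theorems~\ref{A} and~\ref{D}.

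For the unknot, the layered triangulation has $S-3$ tetrahedra when $p\ge4$ \cite{JR}. The other cases follow from $c(S^3)=1$ and $c(\R P^3)=c(L(3,1))=2$.

Otherwise, take a diagram on $S^2\subset S^3$ with $N=c(K)\ge3$ crossings and writhe $w$. We use the standard tunnel spine; compare \cite[Section 2.1]{Mat}. Thicken $K$ to a tube which meets $S^2$ in a regular neighborhood of the projection, with the two strands at each crossing touching along a square of $S^2$. Let $X$ be the union of the boundary of the tube and the part of $S^2$ outside it. This is a special polyhedron, whose $4N$ vertices are the corners of the squares. Its complement consists of two balls and an open solid torus.

The longitude along the top of the tube has slope $w$ and crosses the triple lines of $X$ twice at each undercrossing. A meridian away from the crossings meets the triple lines twice. Resolve the common point of these two curves into two trivalent vertices, so as to obtain a theta graph with slopes $\infty,w-1,w$. Attach to $X$ the product of this graph with an interval, inside the tube.

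The resulting polyhedron has $4N+2N+2+2=6N+4$ vertices, and all its regions are discs. Its complement in the knot exterior consists of two balls and a half-ball. Its dual is a triangulation of the exterior with $6N+4$ tetrahedra and two boundary triangles, whose edges have slopes $\infty,w-1,w$.

Layering one tetrahedron on the boundary moves to any adjacent triangle of the Farey tessellation. Folding the two boundary triangles over an edge performs Dehn filling along the slope which layering on that edge would have introduced; see \cite[Section 3.2]{JRST}. We reach the triangle $\{\infty,-1,0\}$ with $|w|\le N$ layers. From there, the nearest triangle with vertex $p/q$ is at distance $S$, so $S-1$ more layers and a fold produce $M(K,p/q)$. The total is at most $S+7N+3\le S+8N$. This completes the proof of Theorem~\ref{A}.

\section{Computation for rational slopes}

It remains to prove the lower bounds in Theorem~\ref{D}, for which we may take the slope to be positive. We first express the rho invariants of $L(p,q)$ through the continued fraction, and then choose characters with a large third difference.

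\subsection{Rho invariants of lens spaces}

Let $\saw{x}=\{x\}-\frac12$ for $x\notin\Z$, and $\saw{x}=0$ for $x\in\Z$. For coprime $u\ge0$ and $v\ge1$, put
\begin{align*}
s(u,v;x,y)&=\sum_{l\bmod v}\saw{u(l+y)/v+x}\,\saw{(l+y)/v},\\
R(u,v;x,y)&=4s(u,v;0,0)-4s(u,v;x,y).
\end{align*}
By \cite[Proposition 2.12]{APS}, for a suitable orientation and a suitable identification of the character group with $\Z_p$,
\[
\rho(L(p,q),k)=\frac1p\sum_{j=1}^{p-1}\cot\frac{\pi j}p\cot\frac{\pi jq}p\,(1-e^{2\pi ijk/p})=R(q,p;k/p,0).
\]
The second equality follows from $\saw{l/p}=\frac i{2p}\sum_{j=1}^{p-1}\cot(\pi j/p)e^{2\pi ijl/p}$.

When $u,v\ge1$ and $uy+vx\in\Z$, Rademacher's reciprocity law \cite{Rad} gives
\begin{equation}\label{recip}
R(u,v;x,y)+R(v,u;y,x)=\frac uv\beta(y)+\frac vu\beta(x)-\varepsilon(x,y).
\end{equation}
Here $\varepsilon(x,y)=0$ if $x,y\in\Z$, and $\varepsilon(x,y)=1+4\saw{x}\saw{y}$ otherwise. Thus $0\le\varepsilon\le2$. Directly from the definition, we also have $R(u+av,v;x,y)=R(u,v;x+ay,y)$ for integers $a\ge0$.

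Write the Euclidean algorithm as $p_0=p$, $p_1=q$, $p_{i-1}=a_ip_i+p_{i+1}$, ending with $p_m=1$ and $p_{m+1}=0$. Consider sequences in $\R/\Z$ with
\[
x_0=0,\qquad x_{i+1}=x_{i-1}+a_ix_i\quad(1\le i\le m).
\]
The quantity $p_ix_{i-1}+p_{i-1}x_i$ is independent of $i$, so $x_{m+1}=px_1$. Setting $x_1=k/p$ therefore identifies the character group with the group of such sequences having $x_{m+1}=0$.

For a character $x$, put $R_i=R(p_i,p_{i-1};x_i,x_{i-1})$. Then $R_1=\rho(L(p,q),x)$ and $R_{m+1}=0$, while \eqref{recip} becomes
\[
R_i+R_{i+1}=\frac{p_i}{p_{i-1}}\beta(x_{i-1})+\frac{p_{i-1}}{p_i}\beta(x_i)-\varepsilon(x_i,x_{i-1}).
\]
The alternating sum of these equations is
\begin{equation}\label{lens}
\rho(L(p,q),x)=\sum_{i=1}^m(-1)^{i-1}\big(a_i\beta(x_i)-\varepsilon(x_i,x_{i-1})\big).
\end{equation}

\subsection{Choice of characters}

\begin{lemma}\label{approx}
For each $y\in\R^m$, some $x\in\R^m$ represents a character and satisfies $\sum_ia_i|x_i-y_i|\le\frac32m$.
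\end{lemma}

\begin{proof}
Define $B$ by $(Bx)_i=x_{i-1}+a_ix_i-x_{i+1}$, with $x_0=x_{m+1}=0$. Then $x$ represents a character exactly when $Bx\in\Z^m$. Since $\langle Bx,x\rangle=\sum a_ix_i^2\ge\|x\|^2$, the map $B$ is invertible and $\|B^{-1}\|\le1$ in the Euclidean norm.

Choose $x$ so that $Bx$ is a nearest integer vector to $By$, and put $\delta=x-y$. The entries of $B\delta$ have absolute value at most $\frac12$. Hence $\|\delta\|\le\sqrt m/2$, and so $\sum|\delta_i|\le m/2$. Now sum the inequalities $a_i|\delta_i|\le\frac12+|\delta_{i-1}|+|\delta_{i+1}|$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{D}]
Write $S=S(p,q)$ and $M=M(K,p/q)$. By Lemma~\ref{approx}, choose characters $x$ and $z$ approximating $(\frac12,0,\frac12,0,\dots)$ and $(\frac12,\dots,\frac12)$ respectively. We evaluate
\[
\Delta_z^3\rho(x-z)=\rho(x+2z)-3\rho(x+z)+3\rho(x)-\rho(x-z)
\]
using \eqref{lens}.

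If $x$ and $z$ were equal to their targets, the $\beta$-terms would contribute exactly $2S$. Since $\beta$ is 2-Lipschitz, their actual contribution differs from this by at most $2(8+6)\cdot\frac32m=42m$. The $\varepsilon$-terms contribute at most $8m$ in absolute value. By \eqref{rational}, passing from the lens space to $M$ adds four differences of values of $\sigma_K$, which total at most $8g(K)$ in absolute value by \eqref{genus}. Theorem~\ref{E} therefore gives
\[
2c(M)+2\ge2S-50m-8g(K),
\]
which is the first lower bound.

By Lemma~\ref{handles}, $H_1(M)=\Z_p$ has an $h\times h$ presentation matrix whose rows have $\ell^1$-norm at most $3$. So $p\le3^{c(M)+1}$. The Euclidean algorithm, with $a_m\ge2$, gives $p\ge((1+\sqrt5)/2)^m$. Hence $m\le2.3\,(c(M)+1)$, and
\[
S-4g(K)\le c(M)+1+25m\le59\,(c(M)+1).\qedhere
\]
\end{proof}

\begin{thebibliography}{JRST25}

\bibitem[APS75]{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry. II}, Math. Proc. Cambridge Philos. Soc. 78 (1975), 405--432.

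\bibitem[CG78]{CG} A. J. Casson and C. McA. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. 32, Part 2 (1978), 39--53.

\bibitem[Cha14]{Cha2} J. C. Cha, \emph{A topological approach to Cheeger--Gromov universal bounds for von Neumann rho-invariants}, arXiv:1405.1805.

\bibitem[Cha15]{Cha1} J. C. Cha, \emph{Complexity of surgery manifolds and Cheeger--Gromov invariants}, arXiv:1506.00758.

\bibitem[Gil81]{Gil} P. M. Gilmer, \emph{Configurations of surfaces in 4-manifolds}, Trans. Amer. Math. Soc. 264 (1981), 353--380.

\bibitem[HS26]{HS} W. Hobkirk and J. Spreer, \emph{The complexity of $L(3n,1)$}, arXiv:2611.41185.

\bibitem[JR06]{JR} W. Jaco and J. H. Rubinstein, \emph{Layered-triangulations of 3-manifolds}, arXiv:math/0603601.

\bibitem[JRST25]{JRST} W. Jaco, J. H. Rubinstein, J. Spreer and S. Tillmann, \emph{Complexity of 3-manifolds obtained by Dehn filling}, Algebr. Geom. Topol. 25 (2025), 301--327.

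\bibitem[JRT09]{JRT} W. Jaco, J. H. Rubinstein and S. Tillmann, \emph{Minimal triangulations for an infinite family of lens spaces}, J. Topol. 2 (2009), 157--180.

\bibitem[LP22]{LP} M. Lackenby and J. S. Purcell, \emph{The triangulation complexity of elliptic and sol 3-manifolds}, arXiv:2212.04683.

\bibitem[Lim21]{Lim} G. Lim, \emph{Enhanced bounds for rho-invariants for both general and spherical 3-manifolds}, arXiv:2103.12889.

\bibitem[Mat07]{Mat} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, second edition, Springer, 2007.

\bibitem[Rad64]{Rad} H. Rademacher, \emph{Some remarks on certain generalized Dedekind sums}, Acta Arith. 9 (1964), 97--105.

\bibitem[Wal69]{Wall} C. T. C. Wall, \emph{Non-additivity of the signature}, Invent. Math. 7 (1969), 269--274.

\end{thebibliography}

\end{document}
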